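# A Nash embedding theorem for CR manifolds, and non-rational proper maps of balls with any finite boundary regularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every finite $k$, every compact connected embeddable strictly pseudoconvex CR manifold of dimension $2n-1$ has a $C^k$ CR embedding into the unit sphere of $\mathbb C^N$ that induces a prescribed contact form. One can take $N=O(k^n)$, with a constant depending only on $n$, and $N\ge c_nk^{n-1}$ is necessary. The construction also gives non-rational proper holomorphic maps between balls that are $C^k$ up to the boundary. Thus no finite regularity independent of the codimension forces rationality.

## 1. Introduction

Throughout, $n\ge2$, and $M$ is a relatively compact strictly pseudoconvex domain with $C^\infty$ boundary $X$ in an $n$-dimensional complex manifold. We write $A^k(M,\mathbb C^N)$ for the maps that are $C^k$ on $\overline M$ and holomorphic in $M$. A *positive contact form* on $X$ is a form $\theta=i\bar\partial r|_X$, where $r$ is a smooth defining function of $M$. The sphere $S^{2N-1}=\partial\mathbb B^N$ carries the form $\theta_0=i\bar\partial|w|^2$.

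### Previous results

*Embeddings into spheres.* Forstnerič [Fo1] and Faran [Fa] showed that in general $X$ has no $C^\infty$ CR embedding into any sphere. The known positive results weaken the problem in one of three ways.

- **Low regularity.** Løw [Lø] and Forstnerič [Fo1] embedded strictly pseudoconvex domains properly into balls. The maps can be taken continuous up to the boundary.
- **Other targets.** Fornæss [Fs] used a convex domain depending on $M$. Lempert [Le] used the sphere of $\ell^2$, for real-analytic $X$.
- **Approximation.** Herrmann, Hsiao, Marinescu and Shen [HHMS] used semi-classical asymptotics of Toeplitz operators to embed $X$ into small perturbations of spheres. Hsiao and Marinescu [HM] extended these asymptotics to $\overline M$. Herrmann, Hsiao and Lamel [HHL], motivated by Nash's theorem, approximated every embeddable pseudohermitian structure by structures that embed into spheres. In these results the target dimension depends on the accuracy.

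*Maps between balls.* Forstnerič [Fo2] proved that a proper holomorphic map $\mathbb B^n\to\mathbb B^N$ is rational if it is $C^{N-n+1}$ up to the boundary near one boundary point. It has been a long-standing question whether some regularity independent of $N$, such as $C^2$, suffices. Class $C^2$ suffices for $N\le 2n-2$ (Huang [Hu]), and $C^3$ suffices for $N<n(n+1)/2$ (Huang–Ji–Xu [HJX]). In the other direction, Dor [Do] and Hakim [Ha] found continuous non-rational maps in codimension one. Stensønes [St] obtained Hölder exponents below $1/6$ in high codimension.

To my knowledge, both problems were open already for $C^1$ maps.

### New results

In Theorems 1 and 2, $C_n$ depends only on $n$, and $k\ge1$ is any integer.

**Theorem 1.** *Let $N\ge C_nk^n$, and let $\theta$ be a positive contact form on $X$. There is a proper map $F:M\to\mathbb B^N$ in $A^k(M,\mathbb C^N)$ whose restriction to $X$ is a CR embedding into $S^{2N-1}$ with $F^*\theta_0=\theta$. If $M$ is Stein, $F$ can be taken to embed $\overline M$.*

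Every compact connected strictly pseudoconvex CR manifold that embeds in some $\mathbb C^d$ bounds such an $M$ [HL, Oh, He]. Embeddability is automatic in dimension at least five [BdM].

**Theorem 2.** *Let $N\ge C_nk^n$. There are non-rational proper holomorphic embeddings $\mathbb B^n\to\mathbb B^N$ that are $C^k$ on the closed ball. They are dense, for locally uniform convergence, among all holomorphic maps $\mathbb B^n\to\mathbb B^N$.*

By [Fo2], these maps are not $C^{N-n+1}$ near any boundary point.

The next result is a quantitative form of the jet count in [Fo1].

**Theorem 3.** *Suppose $k\ge2$ and $2N\binom{n+k}{n}<\binom{2n-1+k}{2n-1}-2n$. Then there are arbitrarily $C^\infty$-small perturbations $M$ of $\mathbb B^n$ with no proper map to $\mathbb B^N$ in $A^k(M,\mathbb C^N)$.*

Hence the least dimension $N(n,k)$ for which Theorem 1 holds satisfies
$$c_nk^{n-1}\le N(n,k)\le C_nk^n .$$
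I do not determine the exact order.

Theorems 1 and 2 follow from a result that prescribes the 1-jet of $|F|^2$ along $X$.

**Theorem 4.** *There is $C_n'$, depending only on $n$, such that the following holds for $N\ge C_n'k^n$. Let $r$ be a smooth defining function of $M$. Let $f$ be a holomorphic map to $\mathbb C^N$ and $\varphi$ a smooth real function, both defined near $\overline M$, with $\varphi>|f|^2$ on $X$. Then for every sufficiently large $\lambda$ there is $F_\lambda\in A^k(M,\mathbb C^N)$ such that*
$$|F_\lambda|^2-\varphi-\lambda r$$
*vanishes on $X$ together with all its first derivatives. Moreover, $F_\lambda\to f$ locally uniformly in $M$ as $\lambda\to\infty$.*

### The method

We add to $f$ holomorphic wave packets at geometrically increasing frequencies. Their squared moduli add up to a nearly constant function on $X$. This is an elementary discrete counterpart of the kernel asymptotics of [HHMS, HM]. Adding corrections in almost orthogonal directions goes back to Nash [Na] and, in this setting, to [Lø, Fo1].

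Two further ingredients give high regularity in a fixed dimension. First, the previous error is cancelled to high order by a sum-of-squares identity on the Heisenberg group, in the spirit of [CD]. Second, the packets are added one at a time, each in a direction orthogonal to high-order jets of the *sum* of everything before it. This imposes only $O(k^n)$ linear conditions, however many packets overlap.

## 2. Proofs of Theorems 1–3, assuming Theorem 4

We use Grauert's theorem [Gr] in the following form. A slightly larger strictly pseudoconvex domain has a proper holomorphic map onto a Stein space. This map collapses a compact analytic set $\mathcal E\subset M$ to finitely many points and is biholomorphic elsewhere. If $M$ is Stein, $\mathcal E$ is empty.

By general position, there is therefore a holomorphic map $\iota$ from a neighbourhood of $\overline M$ to $\mathbb B^{2n+1}$ that embeds a neighbourhood of $X$. If $M$ is Stein, we may assume that it embeds $\overline M$. We take $C_n$ to be an integer with $C_n\ge C_n'+2n+2$.

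**Proof of Theorem 1.** Write $\theta=i\bar\partial r|_X$. Apply Theorem 4 with $f=0$, $\varphi=1-|\iota|^2$ and a large $\lambda>1$, and put
$$F=\big(\lambda^{-1/2}\iota,\ \lambda^{-1/2}F_\lambda,\ \sqrt{1-1/\lambda}\,\big).$$
Then $|F|^2$ and $1+r$ have the same 1-jet along $X$. So $F(X)\subset S^{2N-1}$ and $F^*\theta_0=i\bar\partial|F|^2|_X=\theta$. The maximum principle gives $|F|<1$ in $M$, so $F$ is proper. The embedding properties are inherited from $\iota$. ∎

**Proof of Theorem 2.** Let $f:\mathbb B^n\to\mathbb B^N$ be holomorphic. After a dilation, $f$ is holomorphic with $|f|<1$ near the closed ball. Write $f=(f',f'')$, where $f'$ has $2n+1$ components.

Approximate $f'$ by a polynomial embedding of the closed ball, and then add a small nonzero multiple of $e^{z_1}$ to one component. Call the result $\tilde f'$. Apply Theorem 4 to $f''$ with $\varphi=1-|\tilde f'|^2$. The maps $(\tilde f',F_\lambda)$ are non-rational proper embeddings of class $C^k$, and they converge to $(\tilde f',f'')$. ∎

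**Proof of Theorem 3.** Write the boundary near $0$ as $\operatorname{Re}z_n=u(z',\operatorname{Im}z_n)$, with $u(0)=0$ and $du(0)=0$. Small perturbations of a ball realize an open set of $k$-jets of $u$, in a space of dimension $\binom{2n-1+k}{2n-1}-2n$.

Suppose $F\in A^k(M,\mathbb C^N)$ maps $M$ properly to $\mathbb B^N$. Its Taylor polynomial $P$ of degree $k$ at $0$ is holomorphic, and $|P|^2=1+o(|z|^k)$ on $X$. By Hopf's lemma, $\partial|P|^2/\partial\operatorname{Re}z_n\neq0$ at $0$. Hence $u$ has the same $k$-jet as the graphing function of $\{|P|^2=|P(0)|^2\}$.

That jet depends smoothly on $P$, which ranges in an open subset of a real vector space of dimension $2N\binom{n+k}n$. So the jets that occur form a set of measure zero. ∎

## 3. Boundary geometry

Fix a defining function $\rho$ that is strictly plurisubharmonic near $X$, and a Riemannian distance $d$. Put $\rho_+=\max(\rho,0)$.

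**Conventions.** The letters $C,c$ denote positive constants that depend **only on $n$**. Constants implied by $\lesssim$, $\asymp$ and $O(\cdot)$ may depend on all fixed data, but not on the points involved or on the scale $\mu$ introduced below. The symbol $o(1)$ refers to $\mu\to\infty$, uniformly in the points. Statements involving $\mu$ hold for all sufficiently large $\mu$, with a threshold depending on the fixed data.

**Lemma 5.** *There are a neighbourhood $U$ of $\overline M$ and holomorphic maps $\zeta_a=(\zeta_a',h_a):U\to\mathbb C^{n-1}\times\mathbb C$, for $a\in X$, bounded with all derivatives uniformly in $a$, such that on $U$*
$$|\zeta_a(z)|\asymp d(z,a),\qquad d(z,a)^2\lesssim|h_a(z)|+\rho_+(z),\tag{1}$$
$$\rho=|\zeta_a'|^2-2\operatorname{Re}h_a+O\big((|\zeta_a'|^2+|h_a|)^{3/2}\big).\tag{2}$$

*Proof.* This is the usual construction of peak functions. In a chart from a fixed finite atlas, write
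$$\rho=-2\operatorname{Re}P_a+L_a(z-a)+O(|z-a|^3),$$
where $P_a$ is a holomorphic quadratic polynomial and $L_a$ is the complex Hessian.

For small $r_0$, let $0\le\chi_a\le1$ be uniformly smooth cutoffs, equal to $1$ for $d(z,a)\le r_0$ and supported in $d(z,a)<2r_0$. Put $\phi_a=\chi_aP_a+1-\chi_a$. Then $2\operatorname{Re}\phi_a+\rho_+\gtrsim d(z,a)^2$.

For small $\varepsilon$, the forms $\bar\partial(1/\phi_a)$, taken to be $0$ for $d(z,a)<r_0$, are therefore a bounded family of smooth closed forms on $\{\rho<\varepsilon\}$. They vanish on a fixed neighbourhood of $\mathcal E$.

Every closed $(0,1)$-form vanishing on that neighbourhood is exact. Indeed, its local primitives, chosen to be $0$ near $\mathcal E$, define a Cousin problem on the Stein reduction. By the open mapping theorem we can solve $\bar\partial u_a=-\bar\partial(1/\phi_a)$ with $u_a$ uniformly bounded on $\{\rho\le\varepsilon/2\}$.

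Add a constant so that $\operatorname{Re}u_a\ge1$ there. Then $1+\phi_au_a=u_a(u_a^{-1}+\phi_a)$ is bounded away from zero on a fixed neighbourhood of $\overline M$. The function
$$h_a=\phi_a/(1+\phi_au_a)$$
is holomorphic there. It satisfies $|h_a|\asymp|\phi_a|$, and $h_a=P_a+O(|P_a|^2)$ near $a$.

Let $\zeta_a'$ consist of $n-1$ bounded linear combinations of the components of $\iota-\iota(a)$, chosen so that $|d\zeta_a'|^2=L_a$ on $T^{1,0}_aX$. After shrinking $U$, we obtain (1) and (2). ∎

By (1), $\zeta_a$ is a chart of uniform size at $a$. By (2), $dh_a(a)=-\partial\rho(a)$. So for $b,x\in X$, the differential of $h_b-h_x$ at $x$ is $O(d(x,b))$. Taylor's formula gives
$$h_b(z)=h_b(x)+h_x(z)+O\big(d(z,x)^2+d(z,x)\,d(x,b)\big).\tag{3}$$

### Scaling to the Heisenberg group

For $Z=(Z',W)$ and $B=(B',B_n)$ in $\mathbb C^{n-1}\times\mathbb C$, put
$$\langle Z\rangle=(1+|Z|^2)^{1/2},\qquad \varrho(Z)=|Z'|^2-2\operatorname{Re}W,$$
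$$T_BZ=\big(Z'-B',\ W+\overline{B_n}-\langle Z',B'\rangle\big).$$
Direct computation gives
$$|1+W|^2=\langle Z\rangle^2-\varrho(Z),\qquad \varrho(T_BZ)=\varrho(Z)+\varrho(B),$$
$$|T_B0|=|B|,\qquad |T_BZ-T_B0|\le(1+|B|)|Z|.\tag{4}$$

For a scale $\mu$ and points $b,x\in X$, define
$$Z_b=Z_b^\mu=(Z_b',W_b)=(\sqrt\mu\,\zeta_b',\ \mu h_b),\qquad \omega_b(x)=\langle Z_b(x)\rangle,$$
$$D_x=D_x^\mu=\{|Z_x|<1/4\},\qquad U_\mu=\{\mu\rho<2/3\}.$$
We write $tD_x=\{|Z_x|<t/4\}$. By (2),
$$\mu\rho\circ Z_x^{-1}\to\varrho\quad\text{in }C^\infty_{\rm loc}(\mathbb C^n),\text{ uniformly in }x.\tag{5}$$
In particular, $D_x\subset U_\mu$.

**Lemma 6.** *Let $b,x\in X$.*

*(a) We have $\omega_b(x)\asymp\omega_x(b)$ and $\mu\,d(x,b)^2\lesssim\omega_b(x)$.*

*(b) If $B=Z_x(b)$ stays bounded, then $Z_b\circ Z_x^{-1}=\mathsf U\circ T_B+o(1)$ in $C^\infty_{\rm loc}$, where $\mathsf U$ is a unitary map of the first $n-1$ variables. In particular, $|Z_b(x)|=|Z_x(b)|+o(1)$.*

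*(c) On $U_\mu$ we have $|1+W_b|\ge\frac12\langle Z_b\rangle$.*

*(d) For $z\in D_x$ we have $|Z_b(z)-Z_b(x)|\le\frac12\omega_b(x)$.*

*Proof.* On $U_\mu$, (1) gives $|Z_b'|^2\lesssim\mu\,d(z,b)^2\lesssim1+|W_b|$. Together with (3) at $z=b$, this proves (a). Together with (2), it gives
$$\varrho(Z_b)=\mu\rho+O(\mu^{-1/2}\langle Z_b\rangle^{3/2}).$$
Hence $|1+W_b|^2\ge(\frac13-o(1))\langle Z_b\rangle^2$, which proves (c).

For (b), let $Z=Z_x(z)$ range over a bounded set. Then $W_b$ is bounded, by (3). Taylor's formula gives $Z_b'=\mathsf A(Z'-B')+o(1)$ with a bounded matrix $\mathsf A$. By (5) at $x$ and at $b$, we have $\varrho(Z_b)=\varrho(Z)+o(1)$, that is,
$$2\operatorname{Re}W_b=|\mathsf A(Z'-B')|^2-|Z'|^2+2\operatorname{Re}W+o(1).$$
The left side is pluriharmonic, so $\mathsf A^*\mathsf A=I+o(1)$. Since $\varrho(B)=o(1)$, the holomorphic function $W_b-(W+\overline{B_n}-\langle Z',B'\rangle)$ has real part $o(1)$, and its value at $Z=B$ is $o(1)$. It is therefore $o(1)$ locally uniformly, with all derivatives.

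For (d), equation (3) and part (a) give $|Z_b(z)-Z_b(x)|\lesssim\omega_b(x)^{1/2}$. This suffices when $\omega_b(x)$ exceeds a fixed threshold. Below the threshold, use (b) and (4). ∎

We measure 1-jets at $x\in X$ by
$$|u|_x=|u|_{x,\mu}=|u(x)|+|\nabla(u\circ Z_x^{-1})(0)|.$$
This seminorm is submultiplicative and non-increasing in $\mu$, and $|du(x)|\lesssim\mu|u|_x$.

For a polynomial $Q(Z,\bar Z)$, let $\|Q\|$ be the sum of the moduli of its coefficients. Let $\psi=Q\,|1+W|^{-2A}$, with $\deg Q\le j$ and an integer $A\ge0$. Lemma 6(c),(d) and Cauchy's estimates on $D_x$ give
$$|\psi(Z_b)|_x\le C^{j+A+1}\|Q\|\,\omega_b(x)^{j-2A}.\tag{6}$$

On each level set of $\varrho$ we use the coordinates $y=(Z',\operatorname{Im}W)\in\mathbb R^{2n-1}$ and Lebesgue measure $dy$. For small $t$, put
$$\hat\psi(t)=\int_{\{\varrho=t\}}\psi\,dy .$$
The set $\{\varrho=0,\ \langle Z\rangle<R\}$ has measure at most $CR^n$. So $\langle Z\rangle^{-n-1}$ is integrable on $\{\varrho=0\}$.

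**Lemma 7.** *Fix $0<\kappa\le1/100$. For large $\mu$ there are a finite set $\Lambda\subset X$ and weights $\sigma_b\ge c\kappa^{2n}$, $b\in\Lambda$, such that the following hold for all $x\in X$.*

*(a) There is $b\in\Lambda$ with $|Z_b(x)|<3\kappa$.*

*(b) We have $\sum_b\sigma_b\,\omega_b(x)^{-n-1}\le C$.*

*(c) Fix a smooth function $g$ and a function $\psi=Q\,|1+W|^{-2A}$, where $\deg Q\le2A-n-3$ and $Q$ is invariant under unitary maps of $Z'$. Then*
$$\Big|\sum_b\sigma_b\,g(b)\,\psi(Z_b)-g\,\hat\psi(\mu\rho)\Big|_x\le C^A\|Q\|\,\kappa\,|g(x)|+o(1).$$

*Proof.* Let $\vartheta=i\bar\partial\rho|_X$, and let $\sigma$ be a constant multiple of the measure $|\vartheta\wedge(d\vartheta)^{n-1}|$. By (5), we can choose the constant so that $\mu^n\sigma$ converges to $dy$ in every chart $Z_x$.

Let $\Lambda$ be a maximal set for which the sets $V_b=X\cap\{|Z_b|<\kappa\}$ are disjoint. Every $V_x$ meets some $V_b$ with $b\in\Lambda$. Using Lemma 6(b) and (4) in the chart centred at a common point, we get $|Z_b(x)|\le2\kappa+\kappa^2+o(1)$. This proves (a).

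Partition $X$ into Borel cells $X_b$ with $V_b\subset X_b\subset\{|Z_b|<3\kappa\}$, and put $\sigma_b=\mu^n\sigma(X_b)$. Then $\sigma_b\ge c\kappa^{2n-1}$.

By Lemma 6(d), $\langle Z_x\rangle$ is within a factor $2$ of $\omega_x(b)$ on $X_b$. By (1), $\mu^n\sigma\{\langle Z_x\rangle<R\}\lesssim R^n$ for all $R\ge1$. A dyadic summation and Lemma 6(a) give
$$\sum_{\omega_x(b)>R}\sigma_b\,\omega_b(x)^{-n-1}\lesssim1/R .\tag{7}$$
For fixed $R$, Lemma 6(b) bounds the sum of the other terms by $C\int_{\{\varrho=0\}}\langle Z\rangle^{-n-1}dy+o(1)$. This proves (b).

For (c), note that $|g-g(x)|_x=o(1)$ and $|g(b)-g(x)|\le o(1)\,\omega_b(x)$. By (6) and (b), we may assume $g=1$. By (6) and (7), the terms with $\omega_x(b)>R$ contribute $O(1/R)$.

Let $\Psi(B)$ be the 1-jet at $0$ of $Z\mapsto\psi(T_BZ)$. For the remaining terms, Lemma 6(b) shows that the 1-jet of $\psi(Z_b)$ in the chart $Z_x$ is $\Psi(B)+o(1)$, where $B=Z_x(b)$. It also shows that $Z_x(X_b)$ lies in the ball of radius $5\kappa\langle B\rangle$ about $B$. On that ball, direct differentiation gives $|\nabla\Psi|\le C^A\|Q\|\langle B\rangle^{-n-2}$.

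The sum is thus a Riemann sum for $\int_{\{\varrho=0\}}\Psi\,dy$. By (b), its error is at most
$$C^A\|Q\|\kappa+o(1)+O(1/R).$$

For fixed $Z$, the map $B\mapsto T_BZ$ takes $\{\varrho=0\}$ onto the level set $\{\varrho=\varrho(Z)\}$ and preserves $dy$. So the integral is the 1-jet of $\hat\psi\circ\varrho$ at $0$, which is the 1-jet of $\hat\psi(\mu\rho)$ at $x$. Let $\mu\to\infty$ and then $R\to\infty$. ∎

## 4. Proof of Theorem 4

### 4.1 Set-up

Put $g=\varphi-|f|^2$. Near $X$, take $\rho=r/g+\Gamma(r/g)^2$, with $\Gamma$ so large that $\rho$ is strictly plurisubharmonic there. Then $g\rho=r+O(r^2)$. Shrink $U$ so that $f$ is holomorphic near $\overline U$. By Lemma 6(a),
$$g(b)\le2g(x)\,\omega_b(x)\qquad(b,x\in X).\tag{8}$$

Set
$$s=4k+n,\qquad m=10s,\qquad \mu_q=K^{2q}\mu_0,\qquad\delta_q=(K^s-1)K^{-sq},$$
so that $\sum_{q\ge1}\delta_q=1$. Here $K\ge100$ is a large constant depending only on $n$, and $\mu_0$ is chosen last.

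None of the finitely many constants $C$ below depends on $K$. Since $m=10s$, we can therefore choose $K$ so that **each factor $C^m$ that occurs is at most $K^{s/2}$, for every $k$**.

Let $I_A=\int_{\{\varrho=0\}}|1+W|^{-2A}dy$. For $A\ge n$ we have $c2^{-A}\le I_A\le C$. By scaling,
$$\int_{\{\varrho=t\}}|1+W|^{-2A}dy=(1-t/2)^{n-2A}I_A .$$
Define
$$\psi_0=\frac{\langle Z\rangle^{4m}}{I_{3m}\,|1+W|^{10m}},\qquad \psi_1=\frac{1-(5m-\frac n2)\varrho}{I_{5m}\,|1+W|^{10m}} .$$
Using $\langle Z\rangle^2=|1+W|^2+\varrho$, we find
$$\hat\psi_0(t)=1+\gamma t+O(t^2),\qquad\hat\psi_1(t)=1+O(t^2),\tag{9}$$
where $\gamma=3m-\frac n2+2mI_{3m+1}/I_{3m}>0$.

We will construct holomorphic maps $w_q:U_{\mu_q}\to\mathbb C^N$ for $q\ge1$. Put $F_0=f$ and $F_q=f+w_1+\dots+w_q$, and define
$$\eta_q=|f|^2+g\sum_{p=1}^q\delta_p(1+\gamma\mu_p\rho)-|F_q|^2,$$
$$E_q(z,\tilde z)=\langle F_q(z),F_q(\tilde z)\rangle-\langle F_{q-1}(z),F_{q-1}(\tilde z)\rangle .$$
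Note that $\eta_0=0$.

**Proposition 8.** *If $N\ge C_n'k^n$ and $\mu_0$ is sufficiently large, the maps $w_q$ can be chosen so that for all $q\ge1$ and $x\in X$:*

*(I) $|w_q|\le K^{2nm}(\delta_qg(x))^{1/2}$ on $D_x^{\mu_q}$;*

*(II) $|E_q|\le K^s\delta_qg(x)$ on $\frac12D_x^{\mu_q}\times\frac12D_x^{\mu_q}$;*

*(III) $|\eta_q|_{x,\mu_q}\le K^{-2s}\delta_qg(x)$;*

*(IV) $|w_q|\lesssim\delta_q^{1/2}/\mu_q$ on each fixed compact subset of $M$.*

**Proposition 8 implies Theorem 4.** Each $D_x^{\mu_q}$ contains a ball about $x$ of radius $\asymp1/\mu_q$. By (I), the maximum principle and Cauchy's estimates,
$$\|w_q\|_{C^k(\overline M)}\lesssim\delta_q^{1/2}\mu_q^k\lesssim\mu_0^kK^{-nq/2}.$$
So $F_q$ converges to some $F$ in $A^k(M,\mathbb C^N)$.

By (III), $|\eta_q|+|d\eta_q|\lesssim\mu_q\delta_q\to0$ at the points of $X$. Hence $|F|^2$ has the same 1-jet along $X$ as
$$|f|^2+g(1+\lambda\rho)=\varphi+\lambda r+O(r^2),\qquad\lambda=\gamma\sum_{q\ge1}\delta_q\mu_q .$$
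This $\lambda$ is a fixed positive multiple of $\mu_0$, so it takes every sufficiently large value. Finally, (IV) shows that $F\to f$ locally uniformly as $\mu_0\to\infty$. ∎

### 4.2 Proof of Proposition 8

Suppose $w_p$ has been constructed for $p<q$. Write $\mu=\mu_q$, $\delta=\delta_q$ and $\eta=\eta_{q-1}$. Objects with no scale indicated are taken at scale $\mu$.

All $o(1)$ terms below tend to zero as $\mu_0\to\infty$, uniformly in $q$. So one choice of $\mu_0$ serves every stage.

By (III) for $q-1$, or trivially if $q=1$,
$$|\eta|_x\le K^{-s}\delta g(x).\tag{10}$$

#### Step 1. The old error is locally a small polynomial

We claim that for each $b\in X$ there is a real polynomial $Q_b(Z,\bar Z)$ of degree at most $m$ such that
$$\|Q_b\|\le C^mK^{-s}\tag{11}$$
and, for all $x\in X$,
$$\big|\eta-\delta g(b)Q_b(Z_b)\big|_x\le C^mK^{1-3s}\,\delta g(x)\,\omega_b(x)^{2m+1}.\tag{12}$$

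We have $\eta=\sum_{1\le p<q}\Delta_p$, where
$$\Delta_p=\delta_pg\,(1+\gamma\mu_p\rho)-E_p(z,z).$$
Near $b$ we use the real coordinates
$$Y^p=(\sqrt{\mu_p}\,\zeta_b',\ \mu_p\operatorname{Im}h_b,\ \mu_p\rho).$$
By (5), $Z_b^{\mu_p}=\Theta(Y^p)+o(1)$ in $C^\infty_{\rm loc}$, where
$$\Theta(Z',\tau,t)=\big(Z',\ \tfrac12(|Z'|^2-t)+i\tau\big).$$

In the chart $Z_b^{\mu_p}$ we can write $E_p(z,z)=e(Z,\bar Z)$. By (II), $e$ is holomorphic and bounded by $K^s\delta_pg(b)$ on the product of two balls of radius $1/8$. Since $\Theta$ and $\bar\Theta$ are fixed polynomial maps vanishing at $0$, the function $e(\Theta,\bar\Theta)$ extends holomorphically to a complex ball of radius $2c$, with the same bound.

We apply Cauchy's estimates to this function. Replacing $\Theta$ by the true coordinate change alters its derivatives of order $m$ by $o(1)\delta_p$. The derivatives of order $m$ of the first term of $\Delta_p$ are also $o(1)\delta_p$. Therefore
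$$|\partial^\beta_{Y^p}\Delta_p|\le C^mm!\,K^s\delta_pg(b)\qquad(|\beta|=m,\ |Y^p|<c).$$

Put $Y=Y^q=(y,t)$. The map $Y\mapsto Y^p$ is linear and diagonal, with entries at most $K^{p-q}$. Summing over $p<q$ gives
$$|\partial_Y^\beta\eta|\le C^mm!\,K^{2s-m}\,\delta g(b)\qquad(|\beta|=m,\ |Y|<cK).$$

Let $P$ be the Taylor polynomial in $Y$ of $\eta/(\delta g(b))$, of degree less than $m$. On $|Y|\le K^{1/2}$, the remainder and its gradient are at most
$$C^mK^{2s-m/2}=C^mK^{-3s}.\tag{13}$$
Write $P=P_0(y)+tP_1(y)+t^2P_2(y,t)$, and set
$$Q_b=P_0(y)+\varrho(Z)P_1(y),\qquad y=(Z',\operatorname{Im}W).$$

Suppose $x\in X$ and $|Z_b(x)|\le K^{1/2}$. By Lemma 6(b), the differential at $x$ of the coordinate change $Z_x\mapsto Y$ and its inverse both have norm at most $C\omega_b(x)^2$.

In particular, (10) and (13) give $|P_0|+|P_1|\le C^mK^{-s}$ on $|y|\le1$. For a polynomial of degree at most $m$, the sum of the moduli of the coefficients is at most $C^m$ times the supremum on the real unit ball, by the inequalities of Bernstein and Cauchy. This proves (11).

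For $|Z_b(x)|\le K^{1/2}$, estimate (12) follows from (13). Indeed, $t^2P_2$ has zero 1-jet along $X$, and $t-\varrho(Z_b)=o(1)$ in $C^1$. The change of coordinates costs a factor of at most $CK$.

For $|Z_b(x)|>K^{1/2}$, estimates (6), (8), (10) and (11) bound the left side of (12) by $C^m\delta g(x)\omega_b(x)^{m+1}$. Since $\omega_b(x)^m\ge K^{5s}$, (12) holds in this case too.

#### Step 2. Scalar wave packets

Take $\Lambda$ and $\sigma_b$ from Lemma 7 with $\kappa=K^{-3s}$. For $b\in\Lambda$, consider the real polynomial
$$H_b=I_{3m}^{-1}(1+|Z|^2)^{2m}+I_{5m}^{-1}\big(1-(5m-\tfrac n2)\varrho\big)Q_b .$$
View it as a Hermitian form in the monomials $Z^\beta$, $|\beta|\le2m$.

The first summand is diagonal, with entries at least $I_{3m}^{-1}\ge c$. By (11), the second has norm at most $C^mK^{-s}\le K^{-s/2}$. So the form is positive definite, and
$$H_b=\sum_{j=1}^J|p_{b,j}|^2,\qquad J\le C^m,$$
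with holomorphic polynomials satisfying $|p_{b,j}|\le H_b^{1/2}\le C^m\langle Z\rangle^{2m}$. Define
$$u_{b,j}=(\delta g(b)\sigma_b)^{1/2}\,\frac{p_{b,j}(Z_b)}{(1+W_b)^{5m}} .$$
By Lemma 6(c), these functions are holomorphic on $U_\mu$.

Let $S=\sum_{b,j}|u_{b,j}|^2$. Since $H_b|1+W|^{-10m}=\psi_0+\psi_1Q_b$, we have
$$\begin{aligned}S-\delta g(1+\gamma\mu\rho)-\eta={}&\delta\Big[\sum_b\sigma_bg(b)\psi_0(Z_b)-g(1+\gamma\mu\rho)\Big]\\&+\eta\Big[\sum_b\sigma_b\psi_1(Z_b)-1\Big]\\&+\sum_b\sigma_b\psi_1(Z_b)\big[\delta g(b)Q_b(Z_b)-\eta\big].\end{aligned}$$
By Lemma 7(c), (9) and (10), the first two terms have seminorm at most $C^m\kappa\,\delta g(x)$. For the third, use (6), (12) and Lemma 7(b). We obtain
$$\big|S-\delta g(1+\gamma\mu\rho)-\eta\big|_x\le C^mK^{1-3s}\delta g(x)\le\tfrac12K^{-2s}\delta g(x).\tag{14}$$

Next, Lemma 6(c),(d) and (8) give
$$\sup_{D_x}|u_{b,j}|\le C^m(\delta g(x)\sigma_b)^{1/2}\,\omega_b(x)^{1-3m}.$$
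By Lemma 7(b), it follows that
$$\sum_{b,j}\sup_{D_x}|u_{b,j}|^2\le C^m\delta g(x).\tag{15}$$
Since $\sigma_b^{1/2}\le C\kappa^{-n}\sigma_b\le CK^{nm}\sigma_b$, we also have
$$\sum_j\sup_{D_x}|u_{b,j}|\le C^mK^{nm}(\delta g(x))^{1/2}\,\sigma_b\,\omega_b(x)^{1-3m}.\tag{16}$$

List the finitely many packets in any order as $u_1,u_2,\dots$. We will take
$$w_q=\sum_iu_iv_i$$
with constant unit vectors $v_i\in\mathbb C^N$. By (16) and Lemma 7(b), **estimate (I) holds for every partial sum, however the $v_i$ are chosen.**

Estimate (IV) also holds for any choice. Indeed, $|u_{b,j}|\lesssim\delta^{1/2}\sigma_b\langle Z_b\rangle^{-3m}$ and $\sum_b\sigma_b\lesssim\mu^n$, while $|Z_b|\gtrsim\sqrt\mu$ on a compact subset of $M$.

#### Step 3. The directions

Put $R=K^{3n+1}$, and let $L$ be the least integer with $(3/4)^L\le1/R$. Both depend only on $n$.

Let $\Lambda'$ be a second set from Lemma 7, at the same scale $\mu$ but with $\kappa=1/100$. For $b\in X$, let $\Lambda'_b$ consist of $b$ and the points $a\in\Lambda'$ with $\omega_b(a)\le2R$. The weights of $\Lambda'$ are at least $c$. So Lemmas 6(b) and 7(b) give $\#\Lambda_b'\le CR^{n+1}$.

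We choose the $v_i$ successively. Suppose $u_i$ is centred at $b\in\Lambda$, and put
$$G_i=F_{q-1}+\sum_{i'<i}u_{i'}v_{i'} .$$
Choose a unit vector $v_i$ orthogonal to all Taylor coefficients of $G_i$ of order less than $Lm$ at all points of $\Lambda_b'$. These are at most $CR^{n+1}(Lm)^n$ conditions. Since $m=10(4k+n)$, such a vector exists when $N\ge C_n'k^n$. This is the only use of the hypothesis on $N$.

The holomorphic function $f_i=\langle G_i,v_i\rangle$ vanishes to order at least $Lm$ on $\Lambda_b'$. We first show that for all $x\in X$,
$$\sup_{D_x}|f_i|\le C^mK^{2nm}(\delta g(x))^{1/2}\,\omega_b(x)^{m+1}.\tag{17}$$

Let $\mathcal T$ denote the Taylor polynomial at $b$ of degree less than $m$ in the coordinates $\zeta_b$, regarded as a function on $U$. Write $G_i=f+\sum_{p=1}^q\tilde w_p$, where $\tilde w_p=w_p$ for $p<q$ and $\tilde w_q$ is the current partial sum. Each $\tilde w_p$ satisfies (I). Since $\mathcal Tf_i=0$,
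$$|f_i|\le|f-\mathcal Tf|+\sum_{p=1}^q|\tilde w_p-\mathcal T\tilde w_p| .$$

Fix $z\in D_x$, and note that $D_x\subset D_x^{\mu_p}$ for $p\le q$. Put
$$\xi=4|Z_b^{\mu_p}(z)|\le6K^{p-q}\omega_b(x),\qquad S_p=K^{2nm}\big(\delta_p\max(g(b),g(x))\big)^{1/2}.$$
By (I) on $D_b^{\mu_p}$, the homogeneous Taylor term of $\tilde w_p$ of degree $j$ has modulus at most $S_p\xi^j$ at $z$.

If $\xi\le\frac12$, the Taylor remainder at $z$ is therefore at most $2S_p\xi^m$. If $\xi>\frac12$, we also use $|\tilde w_p(z)|\le S_p$, and the remainder is at most $(m+1)S_p(2\xi)^m$. In both cases, (8) gives
$$|\tilde w_p-\mathcal T\tilde w_p|(z)\le C^mK^{2nm}(\delta g(x))^{1/2}K^{-(m-s/2)(q-p)}\,\omega_b(x)^{m+1}.$$
These bounds sum geometrically over $p$. Finally,
$$|f-\mathcal Tf|(z)\lesssim|\zeta_b(z)|^m\lesssim\mu^{-m/2}\omega_b(x)^m\le\mu_0^{-m/2}\delta^{1/2}\omega_b(x)^m,$$
which is negligible for large $\mu_0$. This proves (17).

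We now gain a factor $R^{-m}$. We claim that for all $x\in X$,
$$\sup_{\frac12D_x}|f_i|\le C^mK^{2nm}R^{-m}(\delta g(x))^{1/2}\,\omega_b(x)^{2m+1}.\tag{18}$$

If $\omega_b(x)>R$, this follows at once from (17).

If $\omega_b(x)\le R$, choose $a\in\Lambda'$ with $|Z_a(x)|<3/100$. Lemma 6(d) gives $\omega_b(a)\le2\omega_b(x)\le2R$, so $a\in\Lambda_b'$. Lemma 6(b) and (4) give $\frac12D_x\subset\frac34D_a$. Also, $g(a)\le2g(x)$. By the Schwarz lemma,
$$\sup_{\frac12D_x}|f_i|\le(3/4)^{Lm}\sup_{D_a}|f_i|\le R^{-m}\sup_{D_a}|f_i|.$$
Applying (17) at $a$ proves (18).

#### Step 4. Closing the induction

Adding the packets one at a time, and using $|v_i|=1$, we obtain the identity
$$E_q(z,\tilde z)=\sum_iu_i(z)\overline{u_i(\tilde z)}+\Xi(z,\tilde z),$$
where
$$\Xi(z,\tilde z)=\sum_i\Big(f_i(z)\overline{u_i(\tilde z)}+u_i(z)\overline{f_i(\tilde z)}\Big).$$
By (16), (18) and Lemma 7(b), on $\frac12D_x\times\frac12D_x$ we have
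$$|\Xi|\le C^mK^{3nm}R^{-m}\,\delta g(x)\sum_b\sigma_b\,\omega_b(x)^{2-m}\le C^mK^{-m}\delta g(x).$$
Together with (15), this proves (II).

The function $\Xi$ is holomorphic in $z$ and antiholomorphic in $\tilde z$. Cauchy's estimates therefore give
$$|\Xi(z,z)|_x\le C^mK^{-10s}\delta g(x)\le\tfrac12K^{-2s}\delta g(x).$$
Since
$$\eta_q=\eta+\delta g(1+\gamma\mu\rho)-S-\Xi(z,z),$$
this estimate and (14) prove (III). This completes the proof of Proposition 8, and hence of Theorems 4, 1 and 2. ∎
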